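\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand\C{\mathbb{C}}
\newcommand\D{\mathbb{D}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\CP{\mathbb{CP}}
\newcommand\Pcal{\mathcal{P}}
\newcommand\Acal{\mathcal{A}}
\newcommand\br[1]{\langle #1\rangle}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\newcommand\dist{\operatorname{dist}}

\begin{document}
\title[A Picard theorem for minimal surfaces]{A Picard theorem and a second main theorem for minimal surfaces}
\author{Claude}
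\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there are finitely many straight lines in $\R^3$ such that every nonconstant conformal harmonic map $\C\to\R^3$ meets one of them. Their complement is hyperbolic for the minimal metric, and conformal minimal discs in it satisfy the theorems of Landau and Montel. We also prove a second main theorem: the Nevanlinna characteristic of a parabolic annular minimal end is bounded by the counting function of its intersections with these lines, without multiplicities. In particular, such an end of infinite total curvature meets them infinitely often. The same results hold in $\R^n$ for affine subspaces of codimension two. As an application, we answer Forstneri\v c's question whether a hyperbolic domain can contain a parabolic minimal surface.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Two theories have been built on the analogy between minimal surfaces and holomorphic functions: value distribution theory and, much more recently, hyperbolicity theory. In complex analysis, both begin with Picard's theorem. The aim of this paper is to prove the corresponding theorem for minimal surfaces, along with its local and quantitative forms.

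Nevanlinna theory for minimal surfaces was initiated by Beckenbach and Hutchison \cite{BH}, and a second fundamental theorem was given by Beckenbach and Cootz \cite{BC}. Their targets are points of $\R^3$, and the counting function has to be supplemented by a visibility function. No Picard theorem can result, since every finite set is avoided by a plane. Miklyukov and Tkachev studied proper minimal surfaces through the multiplicity of their orthogonal projections, that is, through intersections with continuous families of lines; see \cite{MT,Tkachev}. The known theorems on finitely many omitted targets, such as Fujimoto's \cite{Fujimoto}, concern the Gauss map rather than the position of the surface.

Forstneri\v c and Kalaj \cite{FK} introduced an analogue of the Kobayashi metric, defined by conformal harmonic discs. A domain $\Omega\subset\R^n$ is \emph{hyperbolic} if the derivatives at the origin of conformal harmonic maps $f:\D=\{|z|<1\}\to\Omega$ are bounded, locally uniformly with respect to $f(0)$. Drinovec Drnov\v sek and Forstneri\v c \cite{DF1} obtained criteria for hyperbolicity in terms of convexity and minimal plurisubharmonic functions. Extension theorems across punctures, with hyperbolicity as a hypothesis, are found in \cite{DF1} and in Gaussier and Sukhov \cite{GS}. Forstneri\v c \cite{F} called $\Omega$ \emph{weakly hyperbolic} if all conformal harmonic maps $\C\to\Omega$ are constant, and he proved this for a class of minimally convex domains by constructing bounded minimal plurisubharmonic functions. That method excludes all parabolic minimal surfaces at once, as Liouville's theorem does, and he asked whether a hyperbolic domain can contain one \cite[Problem 4.3]{F}. In the opposite direction, the complement of a line, or of a ball, is flexible and contains an abundance of minimal surfaces parameterized by $\C$; see \cite{DF2}.

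We show that $\R^3$ becomes hyperbolic after the removal of finitely many lines (Theorem \ref{th:landau} and Corollary \ref{cor:picard}), and that the growth of an entire minimal surface is controlled by the number of its intersections with these lines (Theorem \ref{th:smt}). No properness, completeness, embeddedness or curvature assumption is made. In $\R^n$, lines are replaced by affine subspaces of codimension two. The results are thus counterparts of the classical theorems on holomorphic curves omitting hyperplanes (see Green \cite{Green}) and of Rickman's Picard theorem for quasiregular maps \cite{Rickman}. They are stated in Section \ref{sec:main} and proved in Sections \ref{sec:limits}--\ref{sec:smt}. In Section \ref{sec:parabolic} we answer both questions in \cite[Problem 4.3]{F}.

\section{Lines which meet every entire minimal surface}\label{sec:main}

Let $n\ge3$ and write $\br{x}=\sqrt{1+|x|^2}$. Conformal harmonic maps are allowed to have branch points. Denote by $\Pcal$ the compact set of affine maps
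\[
 \pi:\R^n\to\R^2,\qquad \pi(x)=(a_1\cdot x,\,a_2\cdot x)-c,
\]
where $a_1,a_2$ are orthonormal and $|c|\le1$. Their zero sets are the affine subspaces of codimension two which meet the closed unit ball.

\begin{definition}\label{def:net}
A closed set $E\subset\R^n$ is an \emph{$\epsilon$-net} if for every $\pi\in\Pcal$ there is a continuous map $\tilde\pi:\R^n\to\R^2$, without zeros outside $E$, such that $|\tilde\pi(x)-\pi(x)|\le\epsilon\br{x}$ for all $x\in\R^n$.
\end{definition}

By compactness, the zero sets of sufficiently many initial terms of any dense sequence in $\Pcal$ form an $\epsilon$-net. Hence \emph{for every $\epsilon>0$ there is an $\epsilon$-net which is a finite union of affine subspaces of codimension two}. For $n=3$, it may be chosen to consist of pairwise disjoint lines. Curved nets are also allowed: if $\epsilon\le 1$, the preimage of an $\epsilon$-net under a homeomorphism moving each point $x$ by at most $\epsilon\br{x}$ is a $3\epsilon$-net.

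\begin{theorem}\label{th:landau}
For every $n\ge3$ there are constants $\epsilon>0$ and $C>0$ with the following property. If $E\subset\R^n$ is an $\epsilon$-net, then every conformal harmonic map $f:\D\to\R^n\setminus E$ satisfies
\begin{equation}\label{eq:landau}
 \|df_z\|\le \frac{C}{1-|z|^2}\,\br{f(z)}\bigl(1+\log\br{f(z)}\bigr),\qquad z\in\D.
\end{equation}
\end{theorem}

\begin{corollary}\label{cor:picard}
For every $n\ge3$ there is a finite union $E\subset\R^n$ of affine subspaces of codimension two such that the following hold.
\begin{enumerate}[\rm(a)]
\item Every conformal harmonic map $\C\to\R^n\setminus E$ is constant.
\item The domain $\R^n\setminus E$ is hyperbolic.
\item Every sequence of conformal harmonic maps $\D\to\R^n\setminus E$ has a subsequence converging locally uniformly either to a conformal harmonic map $\D\to\R^n$ or to infinity.
\end{enumerate}
\end{corollary}

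Part (b) is immediate from \eqref{eq:landau}, and (a) follows by applying \eqref{eq:landau} on arbitrarily large discs. Integration of \eqref{eq:landau} gives a Harnack inequality for $1+\log\br{f}$, which implies (c).

For a conformal harmonic map $f$ defined near $\{z\in\C:|z|\ge1\}$, let $n_f(r,E)$ be the number of distinct points of $f^{-1}(E)$ in $\{1\le|z|\le r\}$. Set
\[
 T_f(r)=\frac1{2\pi}\int_0^{2\pi}\log\br{f(re^{it})}\,dt,
 \qquad
 \overline N_f(r,E)=\int_1^r n_f(t,E)\,\frac{dt}t.
\]

\begin{theorem}\label{th:smt}
For every $n\ge3$ and $\kappa>0$ there is an $\epsilon>0$ with the following property. If $E\subset\R^n$ is an $\epsilon$-net and $f$ is a conformal harmonic map from a neighbourhood of $\{|z|\ge1\}\subset\C$ to $\R^n$, then
\begin{equation}\label{eq:smt}
 \kappa\,T_f(r)\le\overline N_f(r,E)+O(\log r)
\end{equation}
as $r\to\infty$ outside a set of finite Lebesgue measure.
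\end{theorem}

This gives analogues of Borel's theorem and of the great Picard theorem.

\begin{corollary}\label{cor:great}
The set $E$ in Corollary \ref{cor:picard} can be chosen such that the following also hold.
\begin{enumerate}[\rm(a)]
\item For $f$ as in Theorem \ref{th:smt}, the order of growth of $T_f(r)$ is at most that of $n_f(r,E)$.
\item Let $M$ be a compact Riemann surface with finitely many points removed. If $f:M\to\R^n$ is a nonconstant conformal harmonic map and $f^{-1}(E)$ is finite, then $\partial f$ is meromorphic at the punctures. In particular, $f$ has finite total curvature.
\end{enumerate}
\end{corollary}

\begin{proof}
Take $\kappa=1$. The function $T_f$ is nonnegative and convex in $\log r$ (see \eqref{eq:laplace}), so
\begin{equation}\label{eq:monotone}
 T_f(r)\le T_f(1)+T_f(R)\quad\text{for }1\le r\le R.
\end{equation}
Hence $T_f(r)\le\overline N_f(2r,E)+O(\log r)$ for all large $r$, which proves (a). In (b) we obtain $T_f(r)=O(\log r)$ at each puncture. The submean value inequality shows that $|f|$ grows at most polynomially. So does its gradient, since $f$ is harmonic. Thus $\partial f$ is meromorphic, and the Gauss map extends holomorphically to the compact surface.
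\end{proof}

\begin{remark}\label{rem:sharp}
(a) The dimension of $E$ is the smallest possible. A set of zero $(n-2)$-dimensional Hausdorff measure is avoided by almost every translate of a given $2$-plane.

(b) The order of growth in \eqref{eq:landau} is optimal for a finite union $E$ of subspaces. A generic linear $2$-plane, identified with $\C$, meets $E$ in a subset of a disc $\{|w|<R\}$. Consider the maps $z\mapsto Re^{t(1+z)}$ into this plane as $t\to+\infty$.

(c) Unlike in the theory of holomorphic curves, no number of lines in general position is enough to imply Picard's theorem. The catenoid $x_1^2+x_2^2=\cosh^2x_3$, a conformal harmonic image of $\C$, avoids all lines close to its axis. Since $\cosh t>\sqrt2\,|t|$, it also has positive distance from three mutually orthogonal lines through the origin. A large catenoid therefore avoids any given finite family of lines parallel to the coordinate axes.
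\end{remark}

Our proofs use compactness and give no explicit bound on the number of lines. Three lines never suffice, because a generic plane parallel to two of them meets their union in at most one point.

\begin{problem}
What is the least number of lines in $\R^3$ whose complement is hyperbolic?
\end{problem}

We use rescaling in the manner of Zalcman \cite{Zalcman} and Brody \cite{Brody}. This alone does not give the theorems: when a finite family of lines is viewed from far away, all the lines pass through the origin, and they are omitted by exponential maps into generic planes through the origin. The main point, Lemma \ref{lem:exp}, is that a rapidly growing surface which omits a fine net cannot drift from one such plane to another. It follows that $\log\br{f}$ is almost harmonic. The idea of obtaining value distribution theorems from limits of rescaled potentials is due to Eremenko and Sodin; see \cite{Eremenko} and Lewis \cite{Lewis}. For holomorphic functions, normality with merely continuous omitted targets was studied in \cite{BBHM}.

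\section{Limits of maps omitting nets}\label{sec:limits}

Let $f$ be a conformal harmonic map on a plane domain with coordinate $z=x+iy$. The map $\Phi=f_x-if_y$ is holomorphic, $df=\Re(\Phi\,dz)$, and $\Phi\cdot\Phi=0$, where the dot is extended complex bilinearly. Put
\[
 u=1+\log\br{f},\qquad
 \lambda=\frac{|f_x|}{\br{f}}=\frac{|\Phi|}{\sqrt2\,\br{f}},\qquad
 p=u_x-iu_y=\frac{f\cdot\Phi}{\br{f}^2}.
\]
Conformality and harmonicity give
\begin{equation}\label{eq:laplace}
 |p|=|\nabla u|\le\lambda,\qquad \Delta u=2(\lambda^2-|p|^2)\ge0.
\end{equation}
The quantities belonging to a map $f_k$ are denoted $\Phi_k,u_k,\lambda_k,p_k$. Convergence of maps always means locally uniform convergence. We often use that a limit of continuous maps from a plane domain to $\R^2\setminus\{0\}$ has no isolated zero of nonzero local degree.

We call a sequence of conformal harmonic maps $f_k$ \emph{evasive} on a domain $U\subset\C$ if $f_k$ omits an $\epsilon_k$-net, with $\epsilon_k\to0$, and every compact subset of $U$ lies in the domain of $f_k$ for large $k$. This property passes to subsequences and to holomorphic reparameterizations. For every $\pi\in\Pcal$ it provides continuous maps
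\begin{equation}\label{eq:Pk}
 P_k=\pi\circ f_k+o(\br{f_k})\quad\text{without zeros.}
\end{equation}

\begin{lemma}\label{lem:limit}
Let $(f_k)$ be evasive on $U$, and let $R_k$ be numbers with $\inf R_k>0$. Assume that $f_k/R_k$ converges to a nonconstant map $g$. Then $R_k\to\infty$, and $g$ maps $U$ into a linear $2$-plane $\Lambda$. For a suitable linear isometry $\Lambda\cong\C$, the map $g$ is a holomorphic function without zeros.
\end{lemma}

\begin{proof}
The map $g$ is conformal harmonic. At an immersion point $z$, write $\Lambda_z=dg_z(\R^2)$. Suppose that $R_k\to R<\infty$ along a subsequence. Fix an immersion point $z$ and choose $a$ in the unit ball with $a-Rg(z)\notin\Lambda_z$. There is a linear complement $V$ of $\Lambda_z$ containing $a-Rg(z)$, and $a+V$ is the zero set of some $\pi\in\Pcal$. Then $\pi\circ(Rg)=\lim P_k$ has a nondegenerate zero at $z$, which is impossible. Thus $R_k\to\infty$.

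For linear $\pi\in\Pcal$ we have $P_k/R_k\to\pi\circ g$. The same argument with $a=0$ shows that $g(z)\in\Lambda_z$ at every immersion point. Near an immersion point where $g\ne0$ we can therefore write $g=\alpha\Psi+\bar\alpha\overline\Psi$, where $\Psi=g_x-ig_y$ and $\alpha$ is smooth and nonzero. Differentiating,
\[
 \tfrac12\Psi=\alpha_z\Psi+\alpha\Psi'+(\bar\alpha)_z\overline\Psi.
\]
Taking the dot product with $\Psi$ gives $(\bar\alpha)_z=0$. Hence $\Psi'$ is proportional to $\Psi$, and $\Lambda_z$ is a constant plane $\Lambda$ on an open set. By analyticity, $g(U)\subset\Lambda$. A conformal harmonic map into a plane is holomorphic for one of its orientations. A zero of $g$ would have nonzero local degree, and this is excluded by taking for $\pi$ the orthogonal projection onto $\Lambda$.
\end{proof}

\begin{lemma}\label{lem:exp}
Let $f_k:U\to\R^n$ be evasive, with $\Phi_k=A_kW_k$. Assume that $A_k$ is a holomorphic function, that $A_k$ and $A_k'$ have no zeros, and that $A_k/A_k'\to0$. Assume also that $W_k\to W$, where one component of $W:U\to\C^n$ is identically $1$. Then, along a subsequence, one of the following holds.
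\begin{enumerate}[\rm(a)]
\item $\lambda_k\to0$.
\item $W$ is constant, and $u_k-\log|h_k|\to0$ for some holomorphic functions $h_k$ on $U$ without zeros.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\psi_k=A_k/A_k'$ and $H_k=A_k\psi_k$. Then $H_k'=A_k(1+\psi_k')$, so
\[
 X_k:=H_k/H_k'=\psi_k/(1+\psi_k')\to0.
\]
Let $\varphi_k^\zeta$ be the complex time flow of the vector field $X_k$. For $(z,\zeta)$ in a compact subset of $U\times\C$ it is defined for large $k$, it satisfies $\varphi_k^\zeta(z)\to z$, and
\begin{equation}\label{eq:flow}
 H_k(\varphi_k^\zeta(z))=e^\zeta H_k(z).
\end{equation}
In particular, forward real trajectories leave every compact set on which $X_k$ is holomorphic. Integrating $\Phi_kX_k=H_kW_k/(1+\psi_k')$ along the flow, we obtain
\begin{equation}\label{eq:model}
 f_k(\varphi_k^\zeta(z))=f_k(z)+\Re\bigl((e^\zeta-1)H_k(z)W(z)\bigr)+o(|H_k(z)|).
\end{equation}

Set $\tau_k=|H_k|/\br{f_k}$. Suppose that $z_k\to z\in U$ and $\tau_k(z_k)\ge\delta>0$ along a subsequence, and put $R_k=|H_k(z_k)|\ge\delta$. By \eqref{eq:model}, a further subsequence of the maps $\zeta\mapsto f_k(\varphi_k^\zeta(z_k))/R_k$ converges on $\C$ to
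\[
 c+\Re\bigl(e^{\zeta+i\alpha}W(z)\bigr),\qquad
 c=\lim R_k^{-1}\bigl(f_k-\Re(H_kW)\bigr)(z_k),\quad\alpha\in\R.
\]
The image of this map is an affine plane punctured at $c$. Lemma \ref{lem:limit} gives $R_k\to\infty$ and $c=0$. Consequently, uniformly on the part of a compact set where $\tau_k\ge\delta$,
\begin{equation}\label{eq:asymptotic}
 |H_k|\to\infty,\qquad f_k=\Re(H_kW)+o(|H_k|),\qquad \tau_k=\sqrt2/|W|+o(1).
\end{equation}
Pass to a subsequence such that $\tau_k$ converges at one point. Since $\delta$ is arbitrary, $\tau_k$ is continuous and $U$ is connected, either $\tau_k\to0$ on $U$ or \eqref{eq:asymptotic} holds locally uniformly on all of $U$.

\smallskip
\emph{Case 1: $\tau_k\to0$.} Let $K\subset U$ be compact, and choose $d>0$ such that its closed $d$-neighbourhood $K'$ lies in $U$. On $K'$ we have $\lambda_k|X_k|\le C\tau_k\to0$. Follow the real trajectory from $z\in K$ until the first time $s$ at which it has distance $d$ from $z$. For large $k$, the derivative of $\log\tau_k$ along it is at least $1-\lambda_k|X_k|\ge1/2$, and that of $\log|X_k|$ is $\Re X_k'\le1/2$. Therefore
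\[
 \tau_k(z)e^{s/2}\le\max_{K'}\tau_k,\qquad d\le2|X_k(z)|e^{s/2}.
\]
It follows that $\lambda_k(z)\le C\tau_k(z)/|X_k(z)|\le(2C/d)\max_{K'}\tau_k$, which proves (a).

\smallskip
\emph{Case 2: \eqref{eq:asymptotic} holds on $U$.} If $W$ is constant, then (b) holds with $h_k=e|W|H_k/\sqrt2$. Assume that $W$ is not constant. We shall find a zero of one of the maps \eqref{eq:Pk}.

Let $\Lambda(z)$ be the plane spanned by $\Re W(z)$ and $\Im W(z)$, and fix $z_0\in U$. Since a component of $W$ equals $1$, the equality $\Lambda(z)=\Lambda(z_0)$ means that $W(z)$ is $W(z_0)$ or $\overline{W(z_0)}$. This happens only on a discrete set. Choose a closed disc $B\subset U$ centred at $z_0$ whose boundary avoids this set. Let $\gamma_k:[0,1]\to B$ parameterize the real trajectory of $X_k$ from $z_0$ to $bB$. Along $\gamma_k$ the function $H_k$ has a constant argument $\alpha_k\in[0,2\pi)$. We may assume that $\gamma_k(1)\to z_1\in bB$, so $\Lambda(z_1)\ne\Lambda(z_0)$.

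Choose a unit vector $a_1\in\R^n$ such that $a_1\cdot W$ has no zeros in $B$, and such that $a_1$ is not orthogonal to $\Lambda(z_0)\cap\Lambda(z_1)$ if this intersection is a line. A generic unit vector close to the appropriate coordinate vector will do. Let $\theta$ be a continuous argument of $a_1\cdot W$ on $B$, and set $V=e^{-i\theta}W$. Then $a_1\cdot V>0$, and $\Im V(z)$ spans the line $\Lambda(z)\cap a_1^\perp$. These lines are different for $z=z_0$ and $z=z_1$. Hence there is a unit vector $a_2\perp a_1$ such that $\omega=a_2\cdot\Im V$ satisfies
\[
 \omega(z_0)>0>\omega(z_1).
\]
Let $P_k$ be the maps \eqref{eq:Pk} for $\pi(x)=(a_1\cdot x,a_2\cdot x)$. On the rectangle $[0,1]\times[\pi/4,3\pi/4]$ define
\[
 \sigma_k(s,t)=\varphi_k^{\,i(t-\alpha_k-\theta(\gamma_k(s)))}(\gamma_k(s)).
\]
The flow times are bounded, so $\sigma_k(s,t)-\gamma_k(s)\to0$ uniformly. By \eqref{eq:flow} and \eqref{eq:asymptotic},
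\[
 \frac{P_k(\sigma_k(s,t))}{|H_k(\gamma_k(s))|}
 =\bigl((a_1\cdot V)\cos t,\ (a_2\cdot\Re V)\cos t-\omega\sin t\bigr)+o(1),
\]
where $V$ and $\omega$ are evaluated at $\gamma_k(s)$. After multiplication by a uniformly bounded invertible triangular matrix depending continuously on $s$, this becomes a continuous map without zeros of the form
\[
 \bigl(\cos t,\ -\omega(\gamma_k(s))\sin t\bigr)+o(1).
\]
For large $k$, its first component has opposite signs on the sides $t=\pi/4$ and $t=3\pi/4$, and its second component has opposite signs on the sides $s=0$ and $s=1$. Its degree on the boundary of the rectangle is therefore $\pm1$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{th:landau}}\label{sec:landau}

We shall use the Zalcman--Brody lemma \cite{Zalcman,Brody} in the following form. If holomorphic maps $G_k$ from a disc $B$ to $\CP^{n-1}$ do not form a normal family, then along a subsequence there are $z_k\to z\in B$ and $r_k\to0^+$ such that $G_k(z_k+r_k\zeta)$ converges to a nonconstant entire curve. We also use Rad\'o's theorem: a continuous function which is holomorphic outside its zero set is holomorphic.

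\begin{lemma}\label{lem:holo}
Let $(f_k)$ be evasive on a disc $B$. Assume that $\delta m_k\le\lambda_k\le Cm_k$ on $B$, where $\delta>0$ and $m_k\to\infty$. Then $(\lambda_k-|p_k|)/m_k\to0$, and a subsequence of $p_k/m_k$ converges to a holomorphic function.
\end{lemma}

\begin{proof}
For $z_k\to z\in B$, consider $g_k(\zeta)=f_k(z_k+\zeta/m_k)/\br{f_k(z_k)}$. By \eqref{eq:laplace} we have $|g_k(\zeta)|\le e^{C|\zeta|}$, and $\|(dg_k)_0\|\ge\delta$. Lemma \ref{lem:limit} shows that $\br{f_k(z_k)}\to\infty$ and that every subsequential limit $g$ is an entire function of exponential type without zeros, with values in a linear plane. Thus $g(\zeta)=\Re(e^{c\zeta}w)$, where $c\in\C$, $w\cdot w=0$ and $|w|=\sqrt2$. For $\Psi=g_x-ig_y$ we have
\[
 \Psi'=c\Psi,\qquad g\cdot\Psi/|g|^2=c,\qquad |g_x|/|g|=|c|.
\]
As this applies to every subsequence and every choice of $z_k$, we get, locally uniformly on $B$,
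\begin{equation}\label{eq:ode}
 \lambda_k=|p_k|+o(m_k),\qquad \Phi_k'=p_k\Phi_k+o(m_k|\Phi_k|).
\end{equation}

We claim that the Gauss maps $G_k=[\Phi_k]:B\to\CP^{n-1}$ form a normal family. Otherwise, $G_k(z_k+r_k\zeta)$ converges to a nonconstant curve as above. By \eqref{eq:ode}, the Fubini--Study derivative $|\Phi_k\wedge\Phi_k'|/|\Phi_k|^2$ of $G_k$ is $o(m_k)$, so $m_kr_k\to\infty$. Consider the maps $\tilde f_k(\zeta)=f_k(z_k+r_k\zeta)$. On a small disc we can write $\tilde\Phi_k=A_kW_k$, where $A_k$ is a fixed component of $\tilde\Phi_k$ and $W_k$ has a nonconstant limit. By \eqref{eq:ode},
\[
 |A_k'/A_k|\ge(\delta-o(1))m_kr_k\to\infty.
\]
Also $\tilde\lambda_k\ge\delta m_kr_k\to\infty$. This contradicts Lemma \ref{lem:exp} and proves the claim.

Pass to a subsequence for which $G_k$ converges. Near any point there is a component $A_k$ of $\Phi_k$ with $|\Phi_k|=O(|A_k|)$. There, \eqref{eq:ode} gives $p_k/m_k=A_k'/(m_kA_k)+o(1)$. The holomorphic functions on the right are bounded, so Montel's theorem and a diagonal argument finish the proof.
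\end{proof}

\begin{lemma}\label{lem:entire}
Let $(f_k)$ be evasive on $\C$, with $m_k=\lambda_k(0)>0$. Assume that the functions $\beta_k=\lambda_k/m_k$ are locally uniformly bounded. Assume also that for every compact $K\subset\C$ and $\delta>0$ there is a $\delta'>0$ such that, for large $k$,
\begin{equation}\label{eq:nodrop}
 z\in K,\quad \beta_k(z)\ge\delta,\quad |w-z|<\delta'
 \quad\Longrightarrow\quad\beta_k(w)\ge\delta'.
\end{equation}
Then a subsequence of $\beta_k$ converges to $|Q|$, where $Q$ is an entire function with values in $\C$ or $\C^n$. If $m_k\to\infty$, one can take $Q=\lim p_k/m_k$.
\end{lemma}

\begin{proof}
We may assume that $m_k\to m\in[0,\infty]$. If $m=0$, then $\br{f_k}/\br{f_k(0)}\to1$ by \eqref{eq:laplace}, and we take for $Q$ a limit of the locally bounded holomorphic maps $\Phi_k/(\sqrt2\,m_k\br{f_k(0)})$. If $0<m<\infty$, a subsequence of $f_k/\br{f_k(0)}$ has a nonconstant limit $g$, and by Lemma \ref{lem:limit} we can take $Q=g'/(mg)$.

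Let $m=\infty$ and put $q_k=p_k/m_k$, so $|q_k|\le\beta_k$. Suppose that, along a subsequence, $z_k\to z$ and one of the quantities
\[
 |q_k(z_k)-q_k(z)|,\qquad \beta_k(z_k)-|q_k(z_k)|
\]
stays bounded away from zero. Then so does $\max\{\beta_k(z_k),\beta_k(z)\}$. By \eqref{eq:nodrop}, Lemma \ref{lem:holo} applies on a disc around $z$ and gives a contradiction. Hence $(q_k)$ is equicontinuous and $\beta_k-|q_k|\to0$. A subsequence of $q_k$ converges to a continuous function $Q$. It is holomorphic on $\{Q\ne0\}$ by Lemma \ref{lem:holo}, and hence entire by Rad\'o's theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:landau}]
By M\"obius invariance it suffices to prove \eqref{eq:landau} at $z=0$. Suppose that the theorem is false. After shrinking the discs, we obtain an evasive sequence $f_k$, defined near $\overline\D$, such that the functions $b_k=\lambda_k/u_k$ satisfy $b_k(0)\to\infty$. We choose a scale which controls both the size of $b_k$ and the rate at which it can drop. For $z\in\overline\D$ set
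\[
 S_k(z)=\max\Bigl\{b_k(z),\ \sup_w\bigl(b_k(z)^2/|z-w|\bigr)^{1/3}\Bigr\},
\]
where $w$ ranges over the points of $\overline\D$ with $b_k(w)<b_k(z)/2$, and $\sup\varnothing=0$. Since $b_k^2$ is smooth, $S_k$ is bounded. Choose $z_k\in\D$ at which $(1-|z|)S_k(z)$ is at least half of its supremum. Then $(1-|z_k|)S_k(z_k)\to\infty$, and $S_k\le4S_k(z_k)$ on the disc of radius $(1-|z_k|)/2$ around $z_k$.

Under a substitution $z\mapsto z_k+rz$, both terms in $S_k$ are multiplied by $r$. Take $r=1/S_k(z_k)$ and keep the same notation for the rescaled maps. Now $S_k(0)=1$, and on discs exhausting $\C$ we have $b_k\le4$ and
\begin{equation}\label{eq:drop}
 b_k(w)<b_k(z)/2\quad\Longrightarrow\quad|z-w|\ge b_k(z)^2/64.
\end{equation}
As $|\nabla\log u_k|\le b_k$, the functions $v_k=u_k/u_k(0)$ satisfy
\begin{equation}\label{eq:vk}
 e^{-4|z|}\le v_k(z)\le e^{4|z|}.
\end{equation}
We may assume that $b_k(0)\to b\in[0,1]$.

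Suppose first that $b>0$. If $u_k(0)$ were bounded along a subsequence, then by \eqref{eq:vk} a subsequence of $f_k$ would have a nonconstant limit, contrary to Lemma \ref{lem:limit} with $R_k=1$. So $m_k=\lambda_k(0)\to\infty$. By \eqref{eq:drop} and \eqref{eq:vk}, Lemma \ref{lem:entire} applies to $\beta_k=b_kv_k/b_k(0)$. Along a subsequence, $p_k/m_k$ converges to an entire function $Q$ with $|Q(0)|=1$. Since $u_k(0)/m_k\to1/b$, the functions $u_k/m_k$ converge with their first derivatives to a nonnegative function $v$ with $v_x-iv_y=Q$. This is a nonconstant nonnegative harmonic function on $\C$, a contradiction.

Suppose now that $b=0$. Since $S_k(0)=1$, for large $k$ there is a point $w_k$ with $b_k(w_k)<b_k(0)/2$ and $0<|w_k|\le2b_k(0)^2$. Put $\hat b_k(\zeta)=b_k(w_k\zeta)/b_k(0)$. Then $\hat b_k(0)=1$ and $\hat b_k(1)<1/2$, and \eqref{eq:drop} gives
\[
 \hat b_k(\xi)<\hat b_k(\zeta)/2\quad\Longrightarrow\quad|\zeta-\xi|\ge\hat b_k(\zeta)^2/128.
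\]
Taking $\xi=0$ shows that $\hat b_k(\zeta)^2\le\max\{4,128|\zeta|\}$. By \eqref{eq:vk}, the functions $\beta_k$ of the maps $\zeta\mapsto f_k(w_k\zeta)$ equal $(1+o(1))\hat b_k$, so Lemma \ref{lem:entire} applies to them. A subsequence of $\hat b_k$ converges to $|Q|$, where $Q$ is entire and $|Q(\zeta)|=O(|\zeta|^{1/2})$ at infinity. Thus $Q$ is constant, although $|Q(0)|=1$ and $|Q(1)|\le1/2$. This contradiction completes the proof.
\end{proof}

\section{Proof of Theorem \ref{th:smt}}\label{sec:smt}

The growth of $T_f$ is governed by the measure $\mu=\frac1{2\pi}\Delta u\,dx\,dy$. We shall bound $\mu$ by a small multiple of the number of points at which $f$ meets $E$ or one of the \emph{auxiliary functions}
\begin{equation}\label{eq:aux}
 \phi_j,\quad \phi_j',\quad \phi_j'',\quad \phi_j-\phi_l\qquad(1\le j,l\le n)
\end{equation}
vanishes, where $\Phi=(\phi_1,\ldots,\phi_n)$. Zeros of the second kind are in turn bounded by a fixed multiple of $T_f$, and can be absorbed.

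Call $f$ \emph{regular} on a domain if each of the functions \eqref{eq:aux} either vanishes identically or has no zeros there. This condition is invariant under complex affine changes of the variable. We recall Miranda's theorem \cite{Miranda}: the holomorphic functions $\psi$ on a domain such that $\psi$ omits $0$ and $\psi'$ omits $1$ form a normal family, with $\infty$ allowed as a limit. For its connection with logarithmic derivatives, compare Schwick \cite{Schwick}.

\begin{proposition}\label{prop:unit}
Let $f_k:U\to\R^n$ be an evasive sequence of regular maps. Along a subsequence, there are holomorphic functions $h_k$ on $U$ without zeros such that $u_k-\log|h_k|\to0$.
\end{proposition}

\begin{proof}
We pass to subsequences freely. We may assume that the maps are nonconstant and that the same auxiliary functions vanish identically for all $k$. The quotient of two nonzero components of $\Phi_k$ is either identically $1$ or omits $0$ and $1$. By Montel's theorem, we may assume that each such quotient converges to a holomorphic function or to $\infty$. Having a finite limit defines a total preorder on the nonzero components. Taking a maximal component $A_k$, we obtain $\Phi_k=A_kW_k$ with $W_k\to W$, where one component of $W$ is $1$.

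If $A_k'\not\equiv0$, then $\psi_k=A_k/A_k'$ has no zeros, and $\psi_k'=1-A_kA_k''/(A_k')^2$ either omits $1$ or is identically $1$. In both cases $(\psi_k)$ is normal. By Hurwitz's theorem we may thus assume that either $\psi_k\to0$ or $A_k'/A_k$ is locally uniformly bounded. The latter also covers $A_k'\equiv0$. If $\psi_k\to0$, we apply Lemma \ref{lem:exp}; in its case (a) we can take $h_k$ constant by \eqref{eq:laplace}.

Assume that $A_k'/A_k$ is locally uniformly bounded. Fix $z_0\in U$ and put $R_k=|A_k(z_0)|$. Then $\Phi_k/R_k$ is locally bounded and has norm at least $1$ at $z_0$. Hence we may assume that $(f_k-f_k(z_0))/R_k$ has a nonconstant limit. If $R_k/\br{f_k(z_0)}\to0$, then $u_k-u_k(z_0)\to0$ and we again take $h_k$ constant. Otherwise, along a subsequence, $\inf R_k>0$ and $f_k/R_k$ has a nonconstant limit $g$. By Lemma \ref{lem:limit} we can take $h_k=eR_kg$.
\end{proof}

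The next estimate is independent of the modulus of the annulus, because winding numbers are integers.

\begin{lemma}\label{lem:annulus}
For every $\eta\in(0,1)$ there is an $\epsilon>0$ such that the following holds for all $c\in\C$ and $0\le a<b<\infty$. If $f$ is regular and omits an $\epsilon$-net on $\{\frac23a<|z-c|<\frac32b\}$, then
\[
 \mu(\{a<|z-c|<b\})\le\eta.
\]
\end{lemma}

\begin{proof}
Let $m(t)$ be the mean value of $u$ on the circle $|z-c|=e^t$. This function is smooth and convex, and the increments of $m'$ are the masses of $\mu$ on annuli. We claim that, if $\epsilon$ is small enough, then $\dist(m'(t),\Z)<\eta/2$ whenever $a\le e^t\le b$.

If not, rescaling gives an evasive sequence of regular maps on $\{2/3<|z|<3/2\}$ with $\dist(m_k'(0),\Z)\ge\eta/2$. Take $h_k$ from Proposition \ref{prop:unit}. The mean of $\log|h_k|$ on $|z|=e^t$ is $d_kt+c_k$ with $d_k\in\Z$. The convex functions $m_k(t)-d_kt-c_k$ tend to zero near $t=0$, so their derivatives at $0$ tend to zero. This contradiction proves the claim. By continuity, $m'$ stays within $\eta/2$ of a single integer, and the lemma follows.
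\end{proof}

We need the planar case of a theorem of Grigor'yan, Netrusov and Yau \cite[Theorem 1.1]{GNY}. For an annulus $\Acal=\{a\le|z-c|<b\}$, with $0\le a<b<\infty$, write $2\Acal=\{a/2\le|z-c|<2b\}$. \emph{There is an absolute constant $c_0>0$ such that, for every nonzero finite nonatomic Borel measure $\nu$ on $\C$ and every integer $k\ge1$, there are $k$ annuli $\Acal_j$ with $\nu(\Acal_j)\ge c_0\nu(\C)/k$ whose doubles $2\Acal_j$ are pairwise disjoint.}

Fix $\eta\in(0,1)$, to be specified at the end, and take $\epsilon$ from Lemma \ref{lem:annulus}. Let $E$ and $f$ be as in Theorem \ref{th:smt}. We may assume that $n_f(r,E)$ is finite for all $r$. Let $Z$ be the union of $f^{-1}(E)$ and the zero sets of those auxiliary functions which do not vanish identically. Write $n_Z(r)$ for the number of its points in $\{1\le|z|\le r\}$, and $N_Z(r)=\int_1^rn_Z(t)\,dt/t$. In the rest of this section, $C$ denotes constants depending only on $n$, while constants implicit in $O(\cdot)$ may depend on $f$.

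\begin{lemma}\label{lem:count}
For $2<t<t'$ we have
\[
 \mu(\{2\le|z|\le t\})\le C\eta\Bigl(n_Z(t')+\frac{t'}{t'-t}\Bigr).
\]
\end{lemma}

\begin{proof}
Consider the two shells $\{1\le|z|\le2\}$ and $\{t\le|z|\le t'\}$. Choose a set $Y$ of at most $Ct'/(t'-t)$ points such that every point of either shell is within $w/10$ of $Y$, where $w$ is the width of that shell. Let $\nu$ be the restriction of $\mu$ to $\{2\le|z|\le t\}$; we may assume $\nu\ne0$. Apply the theorem just quoted with $k=n_Z(t')+\#Y+1$. We find an annulus $\Acal=\{a\le|z-c|<b\}$ with $\nu(\Acal)\ge c_0\nu(\C)/k$ such that $2\Acal$ avoids both $Y$ and $Z\cap\{1\le|z|\le t'\}$.

The connected set $\Acal'=\{\frac23a<|z-c|<\frac32b\}$ meets $\{2\le|z|\le t\}$. If it were not contained in $\{1<|z|<t'\}$, it would meet both boundary circles of one of the shells, of width $w$ say. It would then contain a point $z$ of this shell with $|z-c|\ge w/2$. The disc of radius $|z-c|/4\ge w/8$ around $z$ lies in $2\Acal$ and meets $Y$, a contradiction. Hence $f$ is defined and regular on $\Acal'$, and omits $E$ there. Lemma \ref{lem:annulus} gives $\nu(\Acal)\le\eta$, so $\nu(\C)\le\eta k/c_0$.
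\end{proof}

To count the auxiliary zeros we use a crude form of the lemma on the logarithmic derivative. Holomorphic maps to $\C^n=\R^{2n}$ are conformal harmonic, so $T_\Phi$ is defined and satisfies \eqref{eq:monotone}.

\begin{lemma}\label{lem:derivative}
Every conformal harmonic map $f$ from a neighbourhood of $\{|z|\ge1\}$ to a Euclidean space satisfies, for $r\ge3$ and $0<h\le1$,
\[
 T_\Phi(r)\le2T_f(r+3h)+O(\log(r/h)).
\]
\end{lemma}

\begin{proof}
Put $M=1+T_f(1)+T_f(r+3h)$. By \eqref{eq:monotone} and the submean value inequality on discs of radius $h$, we have $u\le CrM/h$ on $\{r-h\le|z|\le r+2h\}$. Since $u\ge1$, \eqref{eq:laplace} gives $\lambda^2\le\frac12\Delta(u^2)$. Integrate this against a cutoff function $\chi\ge0$ which is supported in that annulus, equals $1$ on $S=\{r\le|z|\le r+h\}$, and satisfies $|\Delta\chi|\le C/h^2$. We find that the mean of $\lambda^2$ over $S$ is at most $Cr^2M^2/h^4$. Now average the inequality
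\[
 \log\br{\Phi}\le\log\br{f}+\tfrac12\log(1+2\lambda^2)
\]
over $S$. By \eqref{eq:monotone} and concavity of the logarithm, $T_\Phi(r)\le M+\log M+O(\log(r/h))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:smt}]
Write $T=T_f$. Let $r\ge3$, $0<h\le1/10$ and $\rho=r+h$. For $2<t\le r$ we have
\[
 tT'(t)=2T'(2)+\mu(\{2\le|z|\le t\}).
\]
Apply Lemma \ref{lem:count} with $t'=\sqrt{t\rho}$, for which $t'/(t'-t)\le2\rho/(\rho-t)$, and integrate against $dt/t$. Since
\[
 \int_2^rn_Z(\sqrt{t\rho})\,\frac{dt}t\le2N_Z(\rho),\qquad
 \int_2^r\frac{\rho\,dt}{t(\rho-t)}=\log\frac{r(\rho-2)}{2h},
\]
we obtain
\begin{equation}\label{eq:TZ}
 T(r)\le C\eta\,N_Z(\rho)+O(\log(r/h)).
\end{equation}
Jensen's formula for the auxiliary functions gives
\[
 N_Z(\rho)\le\overline N_f(\rho,E)+C\bigl(T_\Phi(\rho)+T_{\Phi'}(\rho)+T_{\Phi''}(\rho)\bigr)+O(\log\rho).
\]
By Lemma \ref{lem:derivative}, applied successively to $f$, $\Phi$ and $\Phi'$, each of the three characteristics is at most $8T(\rho+9h)+O(\log(r/h))$. Put $R=r+10h$. Then \eqref{eq:TZ} yields, for $3\le r<R\le r+1$,
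\begin{equation}\label{eq:absorb}
 T(r)\le C_1\eta\bigl(\overline N_f(R,E)+T(R)\bigr)+O\Bigl(\log\frac R{R-r}\Bigr),
\end{equation}
where $C_1\ge1$ depends only on $n$. We now fix $\eta=1/(4C_1(\kappa+1))$.

If $T$ is bounded, there is nothing to prove. Otherwise, by convexity, it eventually increases strictly to infinity. For large integers $j$ define $r_j$ by $T(r_j)=2^j$. The intervals $[r_j,r_j+2^{-j}]$ have finite total length. If $R\in[r_j,r_{j+1})$ lies outside them, then $r=R-2^{-j}$ satisfies $T(r)\ge T(R)/2$ and $1/(R-r)\le T(R)$. Hence \eqref{eq:absorb} gives
\[
 (2\kappa+1)\,T(R)\le\overline N_f(R,E)+O(\log R+\log T(R)).
\]
The term $O(\log T(R))$ is absorbed for large $R$, and \eqref{eq:smt} follows.
\end{proof}

\section{Hyperbolic domains containing parabolic minimal surfaces}\label{sec:parabolic}

A conformal surface is \emph{parabolic} if it carries no nonconstant negative subharmonic function. Forstneri\v c found a nonhyperbolic domain in $\R^3$ without parabolic minimal surfaces \cite[Proposition 4.2]{F}. In \cite[Problem 4.3]{F} he asked whether, conversely, a hyperbolic domain can contain such a surface, and whether slabs over parabolic plane domains omitting two points are examples. Both answers are affirmative.

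\begin{proposition}\label{prop:parabolic}
\begin{enumerate}[\rm(a)]
\item For every $n\ge3$ there is a hyperbolic domain of full measure in $\R^n$ containing a parabolic minimal surface which is properly embedded in the domain.
\item If a domain $D\subset\C$ omits at least two points, then $D\times(-c,c)\subset\R^3$ is hyperbolic for every $c>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (a), take $\R^n\setminus E$ from Corollary \ref{cor:picard}. Its intersection with a generic affine $2$-plane is a finitely punctured plane, which is parabolic.

For (b), we show that \eqref{eq:landau} holds for discs in $\Omega=D\times(-c,c)$, with a constant depending on $\Omega$. The proof of Theorem \ref{th:landau} used the nets in only two ways: through Lemma \ref{lem:limit} with $U=\C$, and to show that $W$ is constant in Case 2 of Lemma \ref{lem:exp}. We check both for sequences $f_k=(F_k,t_k)$ with values in $\Omega\subset\C\times\R$.

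Let $f_k/R_k\to g$ on $\C$, with $g$ nonconstant and $\inf R_k>0$. Suppose that $R_k\to R<\infty$ along a subsequence. The third component of $g$ is then bounded, hence constant. So $\lim F_k$ is a nonconstant holomorphic or antiholomorphic function on $\C$. By the degree argument it omits $\C\setminus D$, contrary to Picard's theorem. Thus $R_k\to\infty$, and $g$ takes values in $\C\times\{0\}$. For $a\notin D$ it is the limit of the maps $(F_k-a)/R_k$, which have no zeros, so $g$ has none either. This proves Lemma \ref{lem:limit} in the required form, with $\Lambda=\C\times\{0\}$.

In Case 2 of Lemma \ref{lem:exp}, apply this conclusion to the limits of \eqref{eq:model}. It shows that $\Re W(z)$ and $\Im W(z)$ span $\C\times\{0\}$ for every $z$. Since $W\cdot W=0$ and one component of $W$ is $1$, the map $W$ takes at most two values, so it is constant.
\end{proof}

\begin{thebibliography}{99}

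\bibitem{BBHM} D.~Bargmann, M.~Bonk, A.~Hinkkanen and G.~J.~Martin, Families of meromorphic functions avoiding continuous functions, \emph{J. Anal. Math.} 79 (1999), 379--387.

\bibitem{BC} E.~F.~Beckenbach and T.~A.~Cootz, The second fundamental theorem for meromorphic minimal surfaces, \emph{Bull. Amer. Math. Soc.} 76 (1970), 711--716.

\bibitem{BH} E.~F.~Beckenbach and G.~A.~Hutchison, Meromorphic minimal surfaces, \emph{Pacific J. Math.} 28 (1969), 17--47.

\bibitem{Brody} R.~Brody, Compact manifolds and hyperbolicity, \emph{Trans. Amer. Math. Soc.} 235 (1978), 213--219.

\bibitem{DF1} B.~Drinovec Drnov\v sek and F.~Forstneri\v c, Hyperbolic domains in real Euclidean spaces, \emph{Pure Appl. Math. Q.} 19 (2023); arXiv:2109.06943.

\bibitem{DF2} B.~Drinovec Drnov\v sek and F.~Forstneri\v c, Flexible domains for minimal surfaces in Euclidean spaces, \emph{J. Math. Anal. Appl.} 517 (2023); arXiv:2204.14254.

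\bibitem{Eremenko} A.~Eremenko, Value distribution and potential theory, in \emph{Proceedings of the International Congress of Mathematicians (Beijing, 2002)}, Vol.~II.

\bibitem{F} F.~Forstneri\v c, Domains without parabolic minimal submanifolds and weakly hyperbolic domains, \emph{Bull. Lond. Math. Soc.} 55 (2023), 2778--2792.

\bibitem{FK} F.~Forstneri\v c and D.~Kalaj, Schwarz--Pick lemma for harmonic maps which are conformal at a point, \emph{Anal. PDE} 17 (2024), 981--1003.

\bibitem{Fujimoto} H.~Fujimoto, On the number of exceptional values of the Gauss maps of minimal surfaces, \emph{J. Math. Soc. Japan} 40 (1988), 235--247.

\bibitem{GS} H.~Gaussier and A.~Sukhov, Kobayashi hyperbolicity in Riemannian manifolds, arXiv:2407.15976.

\bibitem{Green} M.~L.~Green, Holomorphic maps into complex projective space omitting hyperplanes, \emph{Trans. Amer. Math. Soc.} 169 (1972), 89--103.

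\bibitem{GNY} A.~Grigor'yan, Yu.~Netrusov and S.-T.~Yau, Eigenvalues of elliptic operators and geometric applications, in \emph{Surveys in Differential Geometry} IX, International Press, 2004, 147--217.

\bibitem{Lewis} J.~L.~Lewis, Picard's theorem and Rickman's theorem by way of Harnack's inequality, \emph{Proc. Amer. Math. Soc.} 122 (1994), 199--206.

\bibitem{MT} V.~M.~Miklyukov and V.~G.~Tkachev, Denjoy--Ahlfors theorem for harmonic functions on Riemannian manifolds and external structure of minimal surfaces, \emph{Comm. Anal. Geom.} 4 (1996); arXiv:0903.2326.

\bibitem{Miranda} C.~Miranda, Sur un nouveau crit\`ere de normalit\'e pour les familles de fonctions holomorphes, \emph{Bull. Soc. Math. France} 63 (1935), 185--196.

\bibitem{Rickman} S.~Rickman, On the number of omitted values of entire quasiregular mappings, \emph{J. Analyse Math.} 37 (1980), 100--117.

\bibitem{Schwick} W.~Schwick, Normality criteria for families of meromorphic functions, \emph{J. Analyse Math.} 52 (1989), 241--289.

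\bibitem{Tkachev} V.~G.~Tkachev, V.~M.~Miklyukov: from dimension 8 to nonassociative algebras, arXiv:1904.08162.

\bibitem{Zalcman} L.~Zalcman, A heuristic principle in complex function theory, \emph{Amer. Math. Monthly} 82 (1975), 813--817.

\end{thebibliography}

\end{document}
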